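# On Rational Zeros of a Pair of Cubic Forms

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that any two rational cubic forms in $n\geq 52$ variables have a common non-trivial rational zero. The proof combines a new criterion for a pair of cubics to have a non-singular zero modulo $p$ with a dilated version of averaged van der Corput differencing.

## 1. Introduction

Let $X\subseteq\mathbb P^{n-1}_{\mathbb Q}$ be the common zero locus of $R$ cubic forms. We call a common zero *non-singular* if the gradients of the forms are linearly independent there. By a theorem of Birch [2], $X$ has a rational point once $n$ is large in terms of $R$, however singular $X$ may be. The least admissible $n$ is known only when $R=1$. Here Heath-Brown [11] showed that $14$ variables suffice, and Bonolis, Browning, Glas and Wang [4] have recently reached the optimal value $10$.

For $R=2$, Schmidt [17] obtained the bound $n\geq 5140$. Work of Wooley, of Dietmann and Wooley, and of Bernert and Hochfilzer lowered this to $627$ (see [1]). Very recently, Dietmann and Wooley [9] proved that $n>30R^2$ suffices, so that the record for a pair stands at $n\geq121$. They also need $121$ variables for a pair over $\mathbb Q_2$, and $105$ over $\mathbb Q_p$ for odd $p$. More is known for smooth complete intersections, where the Hasse principle holds for $n\geq 25R$ by Rydin Myerson [15], and for $R=2$ and $n\geq39$ by Northey and Vishe [14]. These two results do not cover singular systems, and they do not supply the local points.

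In this paper we consider an arbitrary pair $F,G$, and we prove the following result.

**Theorem 1.1.** *Let $F,G\in\mathbb Q[x_1,\dots,x_n]$ be cubic forms with $n\geq52$. Then $F$ and $G$ have a common non-trivial rational zero.*

The proof uses the ten variable theorem of [4]. With [11] in its place, the same argument gives $n\geq56$. Artin's conjecture suggests that the right condition is $n\geq19$, and this remains open.

Theorem 1.1 rests on a local result and a global one. The local result is as follows, where the term *semistable* is recalled in Section 2.

**Theorem 1.2.** *Let $p$ be any prime and let $n\geq52$. Every pair of cubic forms in $n$ variables over $\mathbb Q_p$ has a non-trivial zero over $\mathbb Q_p$. If the pair is semistable, then it has a non-singular zero over $\mathbb Q_p$.*

For a rational cubic form $C$, let $h(C)$ be the least codimension of a rational subspace on which $C$ vanishes. Suppose that $x_0$ is a non-singular real zero of $F,G$. Let $\omega\geq0$ be a smooth function supported in the box $|x-x_0|\leq\rho$, with $\omega(x_0)>0$, and put
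$$N(P):=\sum_{\substack{x\in\mathbb Z^n\\F(x)=G(x)=0}}\omega(x/P).$$

**Theorem 1.3.** *Let $F,G\in\mathbb Z[x_1,\dots,x_n]$ be cubic forms with a non-singular real zero $x_0$, and suppose that $h(aF+bG)\geq43$ for all $(a,b)\in\mathbb Q^2\setminus\{0\}$. If $\rho$ is sufficiently small, then*
$$N(P)=C_XP^{n-6}+O_{F,G,\omega}(P^{n-6-1/100}).$$
*The constant $C_X$ is positive if $F,G$ have a non-singular zero over every $\mathbb Q_p$.*

Dietmann [8] obtained such a formula, for boxes, with $49$ in place of $43$.

We now describe the two new ingredients. A minimal model, as in [9], reduces Theorem 1.2 to a question over $\mathbb F_p$: if every common zero is singular, how large a subspace must one or both of the forms vanish on? In [9] this is approached by counting points. We instead use one or two zeros, or lines of zeros, to write down a few auxiliary equations which force a prescribed form in the pencil to be singular. Warning's theorem gives many solutions of these equations, and they span the subspace that we need. At the prime $2$ this only gives vanishing as a function, so we allow models which are integer-valued without having integral coefficients.

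For Theorem 1.3 we use the circle method. Averaged van der Corput differencing was introduced by Heath-Brown [11]. Its two dimensional form is due to Northey and Vishe [14], who remark that, followed by Weyl differencing, it would treat smooth pairs in $43$ variables. We combine it with the reduction to a rational member of the pencil found by Dietmann [8] and Schindler [16]. The new point is to difference only along multiples of an auxiliary prime $t$. In Heath-Brown's $q$-analogue [10] the step divides the modulus. Here it is coprime to the modulus, and its role is to move the frequency away from its rational approximation. As a result, a single estimate covers all of the minor arcs.

## 2. Background on a pair of cubics

We write $\mathbf F=(F,G)$, and $|x|$ denotes the maximum norm. For a cubic form $C$ over any commutative ring, put $C(x;y):=\nabla C(x)\cdot y$. Let $C(x,y,z)$ be the symmetric trilinear form determined by
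$$C(x+y;z)=C(x;z)+C(x,y,z)+C(y;z).\tag{2.1}$$
Then $C(x;x)=3C(x)$ and $C(x,x,z)=2C(x;z)$. For any vectors $a_i$ we have
$$C\Big(\sum_i t_ia_i\Big)=\sum_it_i^3C(a_i)+\sum_{i\neq j}t_i^2t_jC(a_i;a_j)+\sum_{i<j<k}t_it_jt_kC(a_i,a_j,a_k).\tag{2.2}$$
In particular, $C$ vanishes on the span of any two of its singular zeros.

We say that a non-empty subset of $\mathbb F_p^n$ has *order at most $D$* if it is the zero set of some polynomials, not necessarily homogeneous, whose degrees sum to at most $D$. The following is Warning's second theorem [18].

**Lemma 2.1.** *A set of order at most $D$ has at least $p^{n-D}$ elements. Hence its span has codimension at most $D$.*

Following [9], a pair over a field of characteristic zero is *semistable* if $I(\mathbf F)\neq0$ for some invariant $I$. Here an invariant is a homogeneous integral polynomial of positive degree in the coefficients which is fixed by $\mathrm{SL}_2\times\mathrm{SL}_n$. We collect what we need from [9, Lemmas 2.1, 3.1 and 3.2]. Part (iii) rests on a theorem of Kempf [12].

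**Lemma 2.2.** *Let $\mathbf F$ be a pair of cubic forms in $n$ variables over a field $K$ of characteristic zero.*

(i) *For each non-zero invariant $I$ there is an $e\geq1$ such that*
$$I(A\cdot(\mathbf F\circ M))=(\det A)^e(\det M)^{6e/n}I(\mathbf F)$$
*for all $A\in\mathrm{GL}_2(K)$ and $M\in\mathrm{GL}_n(K)$.*

(ii) *If $\mathbf F$ is semistable, then the affine variety on which $\nabla F$ and $\nabla G$ are linearly dependent has dimension at most $n+1-n/6$.*

(iii) *If $\mathbf F$ is not semistable, then either it has a non-trivial zero over $K$, or some $aF+bG$ with $(a,b)\in K^2\setminus\{0\}$ vanishes on a subspace of $K^n$ of dimension greater than $n/2$.*

The next lemma goes back to Davenport and Lewis [7]. We include a proof, since we need it uniformly in $C$.

**Lemma 2.3.** *Let $C$ be a rational cubic form with $h(C)\geq m$, and let $H\geq1$. The number of $x\in\mathbb Z^n$ with $|x|\leq H$ for which the bilinear form $C(x,\cdot,\cdot)$ has rank $r$ is $O_n(H^{n-m+r})$.*

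*Proof.* We may assume that $r<m$. Let $x$ be such a point, and let $K\subseteq\mathbb Q^n$ be the kernel of $C(x,\cdot,\cdot)$. The minors of size $r+1$ of the Hessian matrix vanish at $x$. Working in a basis adapted to $K$, we see that their differentials at $x$ have common kernel
$$T=\{y\in\mathbb Q^n: C(y,k,k')=0\text{ for all }k,k'\in K\}.$$
Since $6C(y)=C(y,y,y)$, the form $C$ vanishes on $T\cap K$. Thus $T$ has codimension at least $m-r$.

Some $m-r$ of the minors therefore have non-zero Jacobian at $x$ with respect to some $m-r$ of the coordinates. There are $O_n(1)$ ways of making these choices. Once the other $n-m+r$ coordinates are fixed, Bézout's theorem leaves $O_n(1)$ possibilities for $x$. ∎

We can now deduce our main result from the other two.

*Proof of Theorem 1.1.* Suppose that $F,G$ have integer coefficients and no non-trivial rational zero. By [4], every rational cubic form in at least $10$ variables has a non-trivial rational zero. Hence no $aF+bG$ with $(a,b)\in\mathbb Q^2\setminus\{0\}$ vanishes on a rational subspace of dimension $10$, and so
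$$h(aF+bG)\geq n-9\geq43.$$
By Lemma 2.2(iii) the pair is semistable. Theorem 1.2 then gives a non-singular zero over every $\mathbb Q_p$.

The cone in Lemma 2.2(ii) has codimension at least $3$, so some real subspace of dimension $3$ meets it only at the origin. The map $\mathbf F$ is odd, so by the Borsuk–Ulam theorem it vanishes somewhere on the unit sphere of this subspace. That real zero is non-singular. Theorem 1.3 now gives $N(P)\to\infty$, a contradiction. ∎

## 3. Zeros modulo $p$: Initial Consideration

In this section and in Section 4.1, $F$ and $G$ are cubic forms over $\mathbb F_p$, and $Z\subseteq\mathbb F_p^n$ is their set of common zeros. **We assume throughout that $Z$ contains no non-singular zero.** A *member* is a form $aF+bG$ with $(a,b)\in\mathbb F_p^2\setminus\{0\}$, and we change the basis $F,G$ of the pencil freely. Our assumption is mostly used through the implication
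$$z\in Z,\quad F(z;w)\neq0,\quad G(z;w)=0\qquad\Longrightarrow\qquad\nabla G(z)=0,\tag{3.1}$$
which holds for every vector $w$ and every basis. Our aim is the following proposition.

**Proposition 3.1.** *Either some member vanishes at every point of a subspace of codimension at most $8$, or $Z$ contains a subspace of codimension at most $17$.*

### 3.1. One member is singular at every zero

**Lemma 3.2.** *If $\nabla G(z)=0$ for all $z\in Z$, then $G$ vanishes on a subspace of codimension at most $8$.*

*Proof.* For $z,z'\in Z$ we have $G(sz+tz')=0$, while
$$F(sz+tz')=st\big(sF(z;z')+tF(z';z)\big),\qquad\nabla G(sz+tz')=st\,G(z,z',\cdot).$$
It follows that
$$G(z,z',\cdot)=0\quad\text{unless exactly one of }F(z;z'),\ F(z';z)\text{ is zero.}\tag{3.2}$$
If $G(z,z',\cdot)=0$ for all $z,z'\in Z$, then $G$ vanishes on the span of $Z$ by (2.2), and this span has codimension at most $6$. Otherwise choose $x,y\in Z$ with
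$$B:=G(x,y,\cdot)\neq0,\qquad F(x;y)\neq0,\qquad F(y;x)=0.$$
Define
$$T:=\{w\in Z:F(w;x)=F(x;w)^2,\ F(w;y)=F(y;w)^2\},\qquad T':=\{w\in T:F(y;w)=0\}.$$
These sets contain $0$, and have orders at most $10$ and $11$. By (3.2),
$$G(x,w,\cdot)=G(y,w,\cdot)=0\qquad(w\in T).\tag{3.3}$$
In particular $B$ vanishes on $T$.

Let $w,w'\in T'$ and $v=w+w'$. The polynomial $F(sx+ty+v)$ has degree at most one in $t$, and the coefficient of $t$ is
$$s^2F(x;y)+sF(x,y,v)+F(v;y).\tag{3.4}$$
We claim that (3.4) is non-zero for some $s\in\mathbb F_p$. This is clear if $p$ is odd.

If $p=2$, then $x+w\in Z$ and $G(x+w,y,\cdot)=B\neq0$, while $F(y;x+w)=0$. So (3.2) gives $F(x+w;y)=1$. As $F(x;y)=1$ and $F(w;y)=0$, we get $F(x,y,w)=0$. The same holds for $w'$. The middle term of (3.4) is therefore absent, and the claim follows.

We may thus choose $s,t$ with $F(sx+ty+v)=0$. By (2.2) and (3.3), $G$ also vanishes at this point, and its gradient there is $stB+G(w,w',\cdot)$. This gradient must be zero. Hence
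$$G(w,w',w'')=0\qquad(w,w'\in T',\ w''\in T).$$
Together with (2.2) and (3.3), this shows that $G$ vanishes on the span of $T'\cup\{w_1,x,y\}$ for any $w_1\in T$.

By Lemma 2.1, applied to both $T$ and $T'$, we can choose $w_1$ so that $T'\cup\{w_1\}$ spans a space of codimension at most $10$. Finally, $x$ and $y$ are independent modulo the span of $T$. Indeed, if $sx+ty$ lies in that span, then (3.3) gives $tB=sB=0$. ∎

### 3.2. Case: $p$ odd

**Lemma 3.3.** *Let $p$ be odd, and suppose that no member is singular at every point of $Z$. Then $Z$ contains a subspace of codimension at most $17$.*

*Proof.* Take $x\in Z$ at which the Jacobian has rank one, and let $G$ be a member singular at $x$. Take $y\in Z$ with $\nabla G(y)\neq0$, and let $F$ be a member singular at $y$. Then $F,G$ is a basis of the pencil, and the linear forms
$$L:=F(x;\cdot),\qquad M:=G(y;\cdot)$$
are non-zero. Choose $u,v$ with $L(u)=M(v)=1$. Let $T$ be the set of $z\in Z$ such that
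$$L(z)=M(z)=0,\qquad\mathbf F(x,u,z)=\mathbf F(y,v,z)=0,\qquad G(z;x)=F(z;y)=0.$$
It has order at most $16$, and at most $15$ if $L$ and $M$ are proportional. Let $T'$ be the set of $z\in T$ with $\nabla F(z)=\nabla G(z)=0$.

We claim that for $w\in\ker L$ we have
$$G(z;w)=0\quad(z\in T),\qquad G(x,z,w)=0\quad(z\in T').\tag{3.5}$$
If $F(z;x)\neq0$, then $z\notin T'$ and the claim follows from (3.1). Otherwise $sx+z\in Z$ for every $s$. The minor of the Jacobian at $sx+z$ in the directions $u,w$ is
$$m(s)=\big(s^2+F(z;u)\big)\big(sG(x,z,w)+G(z;w)\big)-G(z;u)\big(sF(x,z,w)+F(z;w)\big),$$
and it vanishes for all $s\in\mathbb F_p$. Now $m(1)+m(-1)-2m(0)=2G(z;w)$, and for $z\in T'$ we have $m(1)=G(x,z,w)$. This proves (3.5). By symmetry it also holds with $F,y,M$ in place of $G,x,L$.

For $z\in T$ we therefore have
$$\nabla G(z)=G(z;u)L,\qquad\nabla F(z)=F(z;v)M.\tag{3.6}$$
If $L$ and $M$ are independent, then $G(z;u)F(z;v)=0$ on $T$, and $T'$ is cut out of $T$ by the single quadric $G(z;u)=F(z;v)$. If they are proportional, two quadrics suffice. In both cases $T'$ has order at most $19$.

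By (3.6), $\mathbf F(z;z')=0$ for all $z,z'\in T$. Now let $z\in T'$ and $z'\in T$. Then $z+z'\in Z$, and (3.5) gives $G(z+z';x)=G(x,z,z')=0$. Likewise $F(z+z';y)=0$, so that $z+z'\in T$. By (2.1), it follows that $\mathbf F(z,z',z'')=0$ for every $z''\in T$.

Hence, by (2.2), both forms vanish on the span of $T'$ and any two elements of $T$. The spans of $T'$ and $T$ have codimensions at most $19$ and $16$, so the two elements can be chosen to give codimension at most $17$. ∎

This proves Proposition 3.1 for odd $p$.

## 4. Zeros modulo $p$: Finalisation

### 4.1. Case: $p=2$

The last proof used three points of an affine line, and these are not available over $\mathbb F_2$. We use affine planes instead.

Let $W=\langle x,x'\rangle$ be a two dimensional subspace contained in $Z$. Each member restricts on $W$ either to the zero polynomial or to $s^2t+st^2$. We call $W$ *split* if the latter occurs. In that case exactly one member restricts to zero.

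**Lemma 4.1.** *Let $W=\langle x,x'\rangle$ be split, and let $G$ be the member which restricts to zero. Suppose that $z\in Z$ satisfies*
$$F(x;z)=F(x';z)=F(x,x',z)=0,\qquad G(z;x)=G(z;x')=0.$$
*Then $\nabla G$ vanishes on $W$ and at $z$. If also $F(z;x)=F(z;x')=0$, then $z+W\subseteq Z$ and $G(w,z,\cdot)=0$ for all $w\in W$.*

*Proof.* The three non-trivial zeros of $s^2t+st^2$ are non-singular. So (3.1) shows that $\nabla G$ vanishes on $W$, and hence $G(x,x',\cdot)=0$.

If $F(z;x)$ or $F(z;x')$ is non-zero, then $\nabla G(z)=0$ by (3.1). Otherwise (2.2) gives the polynomial identities
$$F(sx+tx'+z)=s^2t+st^2,\qquad G(sx+tx'+z)=0.$$
Thus $z+W\subseteq Z$. For each non-zero $w\in W$, (3.1) gives
$$0=\nabla G(z+w)=\nabla G(z)+G(w,z,\cdot).$$
Summing over the three choices of $w$ gives $\nabla G(z)=0$, and then $G(w,z,\cdot)=0$. ∎

**Lemma 4.2.** *Suppose that $G$ restricts to the zero polynomial on every two dimensional subspace contained in $Z$. Let $S\subseteq Z$ be a non-empty set with $S+S\subseteq Z$. Suppose that there is a vector $v$ with $F(s;v)=0$ and $G(s;v)=1$ for all $s\in S$. Then $Z$ contains a subspace with at least $\#S$ elements.*

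*Proof.* The first hypothesis says that $G(z;z')=0$ whenever $z,z',z+z'\in Z$. For $s_1,s_2,s_3\in S$, this gives $G(s_1;s_2)=0$ and
$$G(s_1,s_2,s_3)=G(s_1+s_2;s_2+s_3)=0.$$
So $G$ restricts to the zero polynomial on the span of $S$. Moreover $\nabla F$ vanishes on $S$, by (3.1).

Take $s_0,\dots,s_3\in S$ and write
$$\Phi(t):=F\Big(\sum t_is_i\Big)=\sum_{i<j<k}c_{ijk}t_it_jt_k,\qquad g(t):=G\Big(\sum t_is_i;v\Big)=\sum_it_i^2+\sum_{i<j}g_{ij}t_it_j.$$
By (3.1), $g$ vanishes at every non-singular zero of $\Phi$. Suppose that the sum of the four coefficients $c_{ijk}$ is $1$. After permuting the indices, there are two possibilities.

- If $\Phi=t_1t_2t_3$, then the six points at which exactly two of $t_1,t_2,t_3$ equal $1$ are non-singular zeros.
- If $\Phi=t_0(t_1t_2+t_1t_3+t_2t_3)$, then the four points at which $t_0=0$ and at least two of $t_1,t_2,t_3$ equal $1$ are non-singular zeros.

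In each case the sum of $g$ over the listed points is $1$, which is impossible. Therefore
$$F(s_0+s_1,s_0+s_2,s_0+s_3)=\sum c_{ijk}=0.$$

Fix $s_0$ and put $A=s_0+S$. For $a,a'\in A$ we have $F(a)=F(a+a')=0$, so $F(a;a')=F(a';a)$. By (2.2), $F$ vanishes at every point of the span of $A$. So does $G$. ∎

*Proof of Proposition 3.1 for $p=2$.* By Lemma 3.2, we may assume that no member is singular at every point of $Z$.

**Case 1: two different members restrict to zero on split subspaces.** Let $G$ restrict to zero on the split subspace $W=\langle x,x'\rangle$, and $F$ on the split subspace $W'=\langle y,y'\rangle$. Choose the basis of $W'$ so that $F(x;y')=0$. Let $T$ be the set of $z\in Z$ satisfying the seven linear equations
$$F(x;z)=F(x';z)=F(x,x',z)=G(y;z)=G(y';z)=G(y,y',z)=F(x,y',z)=0$$
and the three quadratic equations
$$G(z;x)=0,\qquad F(z;y)=0,\qquad G(z;x')=F(z;y').$$
Then $T$ has order at most $19$.

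Suppose that some $z\in T$ has $G(z;x')=F(z;y')=1$. Both gradients at $z$ are then non-zero, so they are equal. Thus $F(z;x)=0$ and $F(z;x')=1$. Since $\nabla G$ vanishes on $W$ and $F(x;x')=1$, we find that
$$z+x\in Z,\qquad F(z+x;x')=0,\qquad G(z+x;x')=1,\qquad F(z+x;y')=1.$$
This contradicts (3.1). Hence $G(z;x')=F(z;y')=0$ on $T$.

Lemma 4.1, applied to both $W$ and $W'$, now shows that $\nabla F(z)=\nabla G(z)=0$ for $z\in T$. Its second part then gives
$$z+W\subseteq Z,\qquad G(w,z,\cdot)=F(w',z,\cdot)=0\qquad(w\in W,\ w'\in W').$$
By (2.1) and (2.2), $T$ is closed under addition. It is therefore a subspace, of codimension at most $19$. Since $\nabla F$ is non-zero on $W\setminus\{0\}$, we have $T\cap W=\{0\}$. So $T+W\subseteq Z$ has codimension at most $17$.

**Case 2: some member $G$ restricts to zero on every two dimensional subspace of $Z$.** Take $y\in Z$ with $\nabla G(y)\neq0$, and let $F$ be the member singular at $y$. Take $x\in Z$ with $\nabla F(x)\neq0$, and let $C\neq F$ be the member singular at $x$. Two hyperplanes cannot cover the space, so there is a $v$ with $G(y;v)=F(x;v)=1$.

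Let $S$ be the set of $s$ such that
$$\mathbf F(s)=\mathbf F(s+x+y)=0,\qquad\mathbf F(s;v)=\mathbf F(y;v),\qquad\mathbf F(s+x+y;v)=\mathbf F(x;v).$$
It contains $y$. Subtracting the unshifted equations from the shifted ones, we see that its order is at most $6+4+4+2=16$.

For $s\in S$, (3.1) shows that $F$ is singular at $s$ and that $C$ is singular at $s+x+y$. Hence $F(s+s')=C(s+s')=0$ for all $s,s'\in S$, so that $S+S\subseteq Z$. Lemmas 2.1 and 4.2 give a subspace of $Z$ of codimension at most $16$. ∎

To deal with integer-valued models we need one further case. A cubic form over $\mathbb F_2$ which vanishes at every point has the shape $\sum_{i<j}a_{ij}x_ix_j(x_i+x_j)$. For such a form $F$, the expression $F(x;y)$ is an alternating bilinear form, which is zero only when $F$ is the zero polynomial. Also $F(x,y,z)=0$.

**Lemma 4.3.** *Suppose that some member vanishes at every point of $\mathbb F_2^n$ but is not the zero polynomial. Then $Z$ contains a subspace of codimension at most $7$.*

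*Proof.* Call this member $F$. Then $Z$ has order at most $3$.

Suppose first that $F$ is not the zero polynomial on some $W=\langle x,x'\rangle\subseteq Z$, and let $G$ be the member which restricts to zero there. The set
$$T=\{z\in Z:F(x;z)=F(x';z)=G(z;x)=G(z;x')=0\}$$
has order at most $9$, and both parts of Lemma 4.1 apply to its points. As in Case 1, $T$ is a subspace and $T+W\subseteq Z$. Since $F(x;x')=1$, we have $T\cap W=\{0\}$, and the result follows.

We may now assume that $F$ restricts to zero on every two dimensional subspace of $Z$. Suppose that $F(y;v)=1$ for some $y\in Z$ and some $v$, and let $G$ be the member singular at $y$. The set
$$S=\{s\in Z:F(s;v)=1,\ G(s;v)=0\}$$
has order at most $6$. By (3.1), $G$ is singular on $S$, so $S+S\subseteq Z$. Lemma 4.2 then applies, with $F$ and $G$ interchanged.

In the remaining case $Z$ lies in the radical $K$ of the bilinear form $F(\cdot\,;\cdot)$. Choose $u,v$ with $F(u;v)=1$. For $z\in K$, the points $z+u$, $z+v$ and $z+u+v$ lie outside $K$, so $G$ takes the value $1$ at each of them. The second difference of $G$ in the directions $u,v$ is an affine function, so $G$ is affine on $K$. Hence $Z$ is a subspace, and its codimension is at most $3$. ∎

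### 4.2. Proof of Theorem 1.2

A cubic form over $\mathbb Q_p$ in at least $10$ variables has a non-trivial zero [13]. By Lemma 2.2(iii), it therefore suffices to treat a semistable pair. Fix an invariant $I$ which does not vanish at it, and suppose that there is no non-singular zero over $\mathbb Q_p$.

Call a form $C$ *integer-valued* if $C(\mathbb Z_p^n)\subseteq\mathbb Z_p$. Let $e_1,\dots,e_n$ be the standard basis. Evaluation at $e_i$, $e_i\pm e_j$ and $e_i+e_j+e_k$ shows that $2C$ then has coefficients in $\mathbb Z_p$. So $v_p(I)$ is bounded below on the integer-valued pairs in our $\mathrm{GL}_2(\mathbb Q_p)\times\mathrm{GL}_n(\mathbb Q_p)$-orbit. We choose such a pair $F,G$ with $v_p(I)$ least.

Suppose that, after a change of basis in $\mathrm{GL}_2(\mathbb Z_p)$, some $k\in\{1,2\}$ of the forms take values in $p\mathbb Z_p$ on a sublattice of index $p^c$. Restrict to this sublattice and divide those forms by $p$. The new pair is integer-valued, and by Lemma 2.2(i), $v_p(I)$ changes by $e(6c/n-k)$. Thus $c\geq kn/6$. As $n\geq52$, we have
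$$c\geq9\ \text{ if }k=1,\qquad c\geq18\ \text{ if }k=2.\tag{4.1}$$

If $F$ and $G$ have integral coefficients, then by Hensel's lemma their reductions have no non-singular zero. Proposition 3.1 then contradicts (4.1).

Otherwise $p=2$. The reductions of $2F$ and $2G$ vanish at every point, and they span a space of polynomials of dimension $1$ or $2$.

If the dimension is $1$, we may assume that $G$ is integral. Hensel's lemma allows us to apply Lemma 4.3 to the reduction of $(2F,G)$. So $G$ takes even values on a sublattice of index at most $2^7$, contrary to (4.1).

If the dimension is $2$, then each of the three members of the reduction of $(2F,2G)$ is singular only on the radical of a non-zero alternating form. Each radical has codimension at least $2$, so the three radicals do not cover $\mathbb F_2^n$. Any point outside them is a non-singular zero, and it lifts by Hensel's lemma. This contradiction completes the proof. ∎

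## 5. Initial setup

We now turn to Theorem 1.3, whose hypotheses are in force from here on. Implied constants may depend on $F$, $G$, $\omega$ and $\varepsilon$, and $P$ is large.

After permuting the coordinates and taking $\rho$ small, we may assume that
$$\xi\longmapsto(F(\xi),G(\xi),\xi_3,\dots,\xi_n)\tag{5.1}$$
is a diffeomorphism with Lipschitz inverse on a neighbourhood of $\operatorname{Supp}(\omega)$. In particular,
$$|\xi-\xi'|\ll|\mathbf F(\xi)-\mathbf F(\xi')|+\max_{i\geq3}|\xi_i-\xi_i'|\qquad(\xi,\xi'\in\operatorname{Supp}(\omega)).\tag{5.2}$$

By orthogonality,
$$N(P)=\int_{\mathbb R^2/\mathbb Z^2}S(\alpha)\,d\alpha,\qquad S(\alpha):=\sum_{x\in\mathbb Z^n}\omega(x/P)e(\alpha\cdot\mathbf F(x)).$$
Consider representations $\alpha=a/q+z$ with $1\leq q\leq P^{3/2}$ and $(a_1,a_2,q)=1$. We define the *height* of such a representation to be
$$q\max\{1,P^3|z|\}.$$
By Dirichlet's theorem, every $\alpha$ has a representation with $q|z|\leq P^{-3/4}$, and hence one of height at most $P^{9/4}$.

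Let $\mathfrak M$ be the set of $\alpha$ having a representation of height less than $P^{1/5}$. Let $\mathfrak m(D)$ be the set of $\alpha$ having one of height in $[D,2D)$. We will prove the following two results.

**Proposition 5.1.** *For $P^{1/5}\leq D\leq P^{9/4}$ and any $\varepsilon>0$, we have*
$$\int_{\mathfrak m(D)}|S(\alpha)|\,d\alpha\ll P^{n-6+\varepsilon}D^{-1/18}.$$

**Lemma 5.2.** *We have*
$$\int_{\mathfrak M}S(\alpha)\,d\alpha=C_XP^{n-6}+O(P^{n-6-1/100}),$$
*where $C_X>0$ if there is a non-singular zero over every $\mathbb Q_p$.*

The complement of $\mathfrak M$ is covered by the sets $\mathfrak m(D)$ with $D=2^jP^{1/5}\leq P^{9/4}$. By Proposition 5.1 they contribute $O(P^{n-6-1/90+\varepsilon})$ in total. Theorem 1.3 therefore follows from these two results.

## 6. Van der Corput differencing

We write $\|\theta\|$ for the distance from $\theta$ to the nearest integer. We will use Davenport's shrinking lemma [6, Lemma 12.6] in the following form. If $L_1,\dots,L_n$ are real linear forms with a symmetric coefficient matrix, and
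$$\mathcal N(Y):=\#\{y\in\mathbb Z^n:|y|<Y,\ \|L_j(y)\|<YP^{-2}\text{ for all }j\},$$
then
$$\mathcal N(P)\ll_n(P/Y)^n\mathcal N(Y)\qquad(1\leq Y\leq P).\tag{6.1}$$

The next lemma is the averaged differencing of [11] and [14], carried out with step $t$.

**Lemma 6.1.** *There is a constant $c=c(F,G,\omega)$ with the following property. Let $t\in\mathbb N$ and $1\leq H\leq P^{1/2}$ satisfy $tH\leq P$, and put $\delta:=(tHP^2)^{-1}$. Suppose that no two linearly independent vectors $u\in\mathbb Z^2$ satisfy*
$$|u|\leq cH^3,\qquad\|tu\cdot\alpha\|\leq H^2P^{-2}.\tag{6.2}$$
*Then*
$$\int_{|\beta|\leq\delta}|S(\alpha+\beta)|^2\,d\beta\ll P^{2n-6}H^{-43}.$$

*Proof.* Let $\mathcal H$ be the set of $h\in\mathbb N^n$ with $h_1,h_2\leq P/t$ and $h_i\leq H$ for $i\geq3$. Then
$$\#\mathcal H\gg(P/t)^2H^{n-2}.$$
Let $\nu(h)\leq\#\mathcal H$ be the number of ways of writing $h$ as a difference of two elements of $\mathcal H$, and put $\mathbf F_h(x):=\mathbf F(x+th)-\mathbf F(x)$.

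Replace $x$ by $x+th$ in $S$, average over $\mathcal H$, and apply Cauchy's inequality. This gives
$$|S(\alpha+\beta)|^2\ll\frac{P^n}{(\#\mathcal H)^2}\sum_h\nu(h)\sum_x\omega\Big(\frac{x+th}P\Big)\omega\Big(\frac xP\Big)e\big((\alpha+\beta)\cdot\mathbf F_h(x)\big).$$

Fix a Schwartz function $K\geq0$ on $\mathbb R^2$ which is at least $1$ on $[-1,1]^2$, and whose transform $\hat K(\eta)=\int K(\beta)e(\beta\cdot\eta)\,d\beta$ has compact support. Multiplying by $K(\beta/\delta)$ and integrating, we obtain
$$\int_{|\beta|\leq\delta}|S(\alpha+\beta)|^2d\beta\ll\frac{\delta^2P^n}{\#\mathcal H}\sum_{h\in\mathcal H-\mathcal H}|T_h|\ll P^{n-6}H^{-n}\sum_{h\in\mathcal H-\mathcal H}|T_h|,\tag{6.3}$$
where
$$T_h:=\sum_x\omega_h(x/P)e(\alpha\cdot\mathbf F_h(x)),\qquad\omega_h(\xi):=\omega(\xi+th/P)\,\omega(\xi)\,\hat K\big(\delta\mathbf F_h(P\xi)\big).$$

If $\omega_h(\xi)\neq0$, then $|\mathbf F_h(P\xi)|\ll tHP^2$. Since $|h_i|\leq H$ for $i\geq3$, the bound (5.2) gives $|h|\ll H$. For such $h$, the polynomials $\delta\mathbf F_h(P\xi)$ have bounded coefficients, because $tH\leq P$. So each derivative of $\omega_h$ is bounded uniformly in $h$, $t$, $H$ and $P$.

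Put $L_j(y):=t\alpha\cdot\mathbf F(h,y,e_j)$. Squaring $T_h$ and applying Poisson summation to the resulting linear sums, we find that
$$|T_h|^2\ll P^n\sum_{|y|\ll P}\prod_{j=1}^n\big(1+P\|L_j(y)\|\big)^{-2}.$$
Divide the range of $y$ into $O(1)$ boxes of side $P/2$, and divide $\mathbb R^n/\mathbb Z^n$ into boxes of side about $1/(2P)$. Suppose that $y,y'$ lie in the same box of the first kind, and that their images under $(L_j)$ lie in the same box of the second kind. Then $y-y'$ is counted by $\mathcal N(P)$. Hence (6.1) gives
$$|T_h|^2\ll P^n\mathcal N(P)\ll P^{2n}H^{-2n}\mathcal N(H^2).\tag{6.4}$$

If $|h|\ll H$ and $y$ is counted by $\mathcal N(H^2)$, then each vector $u=\mathbf F(h,y,e_j)$ satisfies (6.2), for a suitable $c$. By hypothesis these vectors all lie on one rational line, which does not depend on $h$, $y$ or $j$. So there is a form $C=aF+bG$, with $(a,b)\in\mathbb Q^2\setminus\{0\}$, such that $C(h,y,\cdot)=0$ for all such $h$ and $y$.

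If $C(h,\cdot,\cdot)$ has rank $r$, it follows that $\mathcal N(H^2)\ll H^{2(n-r)}$. Then (6.4) gives $|T_h|\ll P^nH^{-r}$. Lemma 2.3 with $m=43$ now yields
$$\sum_h|T_h|\ll\sum_{r=0}^nH^{n-43+r}P^nH^{-r}\ll P^nH^{n-43}.$$
Substituting this into (6.3) proves the lemma. ∎

## 7. Minor Arcs Estimate

In this section we prove Proposition 5.1. We may assume that $\varepsilon<1/30$. Put
$$H_0:=\min\{D^{1/6},P^{1/4}\},\qquad H:=H_0P^{-\varepsilon},\qquad t_0:=H_0^5P^{1+\varepsilon}/D.$$
Since $P^{1/5}\leq D\leq P^{9/4}$, we have
$$H\geq1,\qquad H_0^6\leq D\leq H_0^9,\qquad t_0\geq P^\varepsilon,\qquad t_0H\leq P.\tag{7.1}$$

Let $\alpha=a/q+z$ have height in $[D,2D)$. Since $q$ has $O(\log P)$ prime factors, there is a prime $t\in(t_0/2,t_0]$ which does not divide $q$. We fix one such $t$ for each $q$.

We first check the hypothesis of Lemma 6.1. If $u$ satisfies (6.2), then
$$q\|tu\cdot\alpha\|\leq P^{3/2}H^2P^{-2}\leq P^{-2\varepsilon},\qquad q|tu\cdot z|\ll tH^3DP^{-3}\leq H_0^8P^{-2-2\varepsilon}\leq P^{-2\varepsilon}.$$
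Thus $\|tu\cdot a/q\|<1/q$. As $(t,q)=1$, we deduce that
$$u\cdot a\equiv0\pmod q,\qquad|tu\cdot z|\leq H^2P^{-2}.$$

Suppose that two such vectors have determinant $\Delta\neq0$. Since $(a_1,a_2,q)=1$, the congruences give $q\mid\Delta$. Hence
$$q\leq|\Delta|\ll H^6\leq DP^{-6\varepsilon}.$$
By Cramer's rule, we also have
$$qP^3|z|\leq|\Delta|P^3|z|\ll H^5P/t\ll DP^{-6\varepsilon}.$$
This is impossible for large $P$, because the height is at least $D$.

Lemma 6.1 therefore applies, with $\delta\asymp DH_0^{-6}P^{-3}$. By Cauchy's inequality,
$$\int_{|\beta|\leq\delta}|S(\alpha+\beta)|\,d\beta\ll\delta P^{n-3}H^{-43/2}\ll P^{n-6}DH_0^{-6}H^{-43/2}.\tag{7.2}$$

It remains to count these squares. We have $q\leq\min\{2D,P^{3/2}\}\leq2H_0^6$. For fixed $a$ and $q$, the admissible $z$ satisfy
$$|z|\leq2D/(qP^3)\ll\delta H_0^6/q.$$
They are therefore covered by $O(H_0^{12}/q^2)$ squares of the type in (7.2), each centred at an admissible point. Summing over $a$ and $q$ gives $O(H_0^{18})$ squares in all. By (7.1),
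$$\int_{\mathfrak m(D)}|S(\alpha)|\,d\alpha\ll P^{n-6+22\varepsilon}DH_0^{12-43/2}\leq P^{n-6+22\varepsilon}H_0^{-1/2}\leq P^{n-6+22\varepsilon}D^{-1/18}.$$
The proposition follows on redefining $\varepsilon$. ∎

## 8. Major Arcs

It remains to prove Lemma 5.2. Put
$$S_{a,q}:=\sum_{x\bmod q}e\big(a\cdot\mathbf F(x)/q\big),\qquad J(\gamma):=\int_{\mathbb R^n}\omega(\xi)e(\gamma\cdot\mathbf F(\xi))\,d\xi.$$
Split $x$ into residue classes modulo $q$ and compare each sum with an integral, as in [3, Section 5]. For $q\leq P$ this gives
$$S(a/q+z)=P^nq^{-n}S_{a,q}J(P^3z)+O\big(P^{n-1}q\max\{1,P^3|z|\}\big).\tag{8.1}$$
For large $P$, the arcs of height less than $2P^{1/5}$ about distinct points $a/q$ are disjoint. Their total measure is $O(P^{-6+3/5})$. The error term in (8.1) therefore contributes $O(P^{n-6-1/5})$ to an integral over them.

### 8.1. Convergence of the singular series

Let a star denote summation over $a\bmod q$ with $(a_1,a_2,q)=1$, and define
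$$\Psi(D):=\sum_{q\geq1}\ \sideset{}{^*}\sum_{a}q^{-n}|S_{a,q}|\int_{D\leq q\max\{1,|\gamma|\}<2D}|J(\gamma)|\,d\gamma.$$
This quantity does not depend on $P$. We may therefore take $P=D^5$, and compare (8.1) with Proposition 5.1. We find that
$$\Psi(D)\ll D^{-1/18+\varepsilon}.$$
Summing over dyadic $D$ shows that
$$\mathfrak S:=\sum_{q\geq1}\ \sideset{}{^*}\sum_aq^{-n}S_{a,q},\qquad\mathfrak J:=\int_{\mathbb R^2}J(\gamma)\,d\gamma$$
converge absolutely. It also shows that the part of the product $\mathfrak S\mathfrak J$ with $q\max\{1,|\gamma|\}\geq P^{1/5}$ is $O(P^{-1/90+\varepsilon})$. Integrating (8.1) over $\mathfrak M$ now gives the formula of Lemma 5.2, with $C_X=\mathfrak S\mathfrak J$.

### 8.2. Positivity of the leading constant

The change of variables (5.1) expresses $J$ as the Fourier transform of a smooth, compactly supported function $\psi\geq0$ on $\mathbb R^2$. Since $\mathbf F(x_0)=0$ and $\omega(x_0)>0$, we have $\psi(0)>0$. By Fourier inversion, $\mathfrak J=\psi(0)>0$.

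As usual (see [3, Section 7] or [5, Chapter 8]), $\mathfrak S$ is the absolutely convergent product of the local densities
$$\sigma_p=\lim_{k\to\infty}p^{k(2-n)}\#\{x\bmod p^k:\mathbf F(x)\equiv0\bmod p^k\}.$$
By Hensel's lemma, $\sigma_p>0$ whenever there is a non-singular zero over $\mathbb Q_p$. If this holds for every $p$, then $\mathfrak S>0$. This completes the proof of Lemma 5.2, and with it the proofs of Theorems 1.3 and 1.1. ∎
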